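# A modular description of modular curves of arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne and Rapoport attach to every open subgroup $H\subset \mathrm{GL}_2(\widehat{\mathbb Z})$ a modular stack $\mathscr X_H$ over $\mathbb Z$ by normalization. Moduli interpretations of $\mathscr X_H$ are known only for special $H$, and $\mathscr X_H$ need not be regular. We define Drinfeld $H$-structures on generalized elliptic curves, for every $H$ and over every base, and prove that their moduli stack $\mathscr X(H)$ is regular, proper, and flat over $\mathbb Z$. It equals $\mathscr X_H$ wherever the latter is regular, hence away from finitely many points, and it is the unique regular model of this kind. All transition maps and Hecke correspondences between these stacks are flat. Away from the supersingular points in characteristics dividing the level, we also describe the functor of points of $\mathscr X_H$ itself and determine its singularities, again for every $H$.

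## 1. Introduction

**1.1. Integral models of arbitrary level.** Let $H\subset \mathrm{GL}_2(\widehat{\mathbb Z})$ be an open subgroup. Choose $n$ with $\Gamma(n)\subset H$, and let $\overline H$ be the image of $H$ in $\mathrm{GL}_2(\mathbb Z/n\mathbb Z)$. Over $\mathbb Z[\frac1n]$, a level $H$ structure on an elliptic curve is an $\overline H$-orbit of bases of its $n$-torsion. The stack $\mathscr X_H$ of [DR73, IV.3.3] is the normalization of $\mathscr X(1)$ in the moduli stack of these structures.

This definition does not say what $\mathscr X_H$ parametrizes in characteristics dividing $n$. For the classical levels, Katz and Mazur [KM85] answered that question on the elliptic curve locus and proved regularity there. The cusps were treated by Conrad [Con07] for $\Gamma(n)$, $\Gamma_1(n)$, and some variants, and by Česnavičius [Čes17], following an idea of Deligne, for $\Gamma_0(n)$. For general $H$, both the modular description and the regularity are recorded as unknown in [Čes17, §4.1]. They are the subject of this paper.

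**1.2. Pathologies of $\mathscr X_H$.** In the descriptions just cited, every level structure comes fppf locally from a Drinfeld basis. This property can hold only if $\mathscr X_H$ is regular (Theorem 2.4 (b)), and regularity fails for very common $H$. For example, let $p$ be an odd prime and let $H$ be Serre's subgroup of index $2$, on which the sign of $h \bmod 2$ equals the Legendre symbol of $\det h$ modulo $p$. At its cusp in characteristic $p$, the stack $\mathscr X_H$ has the singularity $y^2=pq$ (Example 4.5).

A theory of Drinfeld structures of arbitrary level must therefore change $\mathscr X_H$. The quotient stack $[\mathscr X(n)/\overline H]$ is regular, but it changes too much. It depends on $n$, and it typically has extra automorphisms along entire divisors, even for $H=\mathrm{GL}_2(\widehat{\mathbb Z})$. We will see that it suffices to change the singular points, and that there is exactly one way to do so without blowing them up.

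**1.3. Drinfeld $H$-structures.** For $E\in\mathscr X(1)(S)$, let $P_E=\mathscr X(n)\times_{\mathscr X(1)}S$ be the scheme of Drinfeld bases. In bad characteristics, the action of $\overline H$ on $P_E$ does not determine a good notion of an orbit. We supplement it with *divided differences*: those operators $\sum_{h\in\overline H}b_h h$ with rational function coefficients that preserve regular functions on $\mathscr X(n)$. A Drinfeld $H$-structure on $E$ is a finite locally free $S$-scheme $Z$ of rank $\#\overline H$, together with a map $Z\to P_E$ and a compatible Galois action of the divided differences (Definition 3.2). Let $\mathscr X(H)$ be the moduli stack of curves with such a structure.

**Theorem 1.4** (Theorems 3.3 and 3.5). *Let $H\subset \mathrm{GL}_2(\widehat{\mathbb Z})$ be any open subgroup.*

(a) *The stack $\mathscr X(H)$ is algebraic and regular, has finite diagonal, and is proper, flat, and quasi-finite over $\mathscr X(1)$. The map $\mathscr X(n)\to\mathscr X(H)$ is finite locally free of rank $\#\overline H$.*

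(b) *There is a map $\mathscr X(H)\to\mathscr X_H$ that is an isomorphism precisely over the regular locus of $\mathscr X_H$. The complement of this locus is a finite set of closed points.*

(c) *Every regular algebraic stack with finite diagonal that is proper, flat, and quasi-finite over $\mathscr X(1)$ and agrees with $\mathscr X_H$ away from finitely many closed points of $\mathscr X(1)$ is isomorphic to $\mathscr X(H)$.*

(d) *For $H'\subset H$, the map $\mathscr X(H')\to\mathscr X(H)$ is proper, flat, and quasi-finite. Every Hecke correspondence extends over $\mathbb Z$ to a pair of maps with these properties.*

Artin stacks are unavoidable here: for every $p$ there is an $H$ such that $\mathscr X(H)$ is not Deligne–Mumford in characteristic $p$ (Example 4.8).

**1.5. The cusps and the ordinary locus.** Call a generalized elliptic curve *$n$-ordinary* if none of its geometric fibers is supersingular of characteristic dividing $n$. This includes all the cusps. For such curves the divided differences can be eliminated. Definition 5.2 says when two Drinfeld bases are *$H$-equivalent*, purely in terms of equalities of Cartier divisors. This gives a modular description of $\mathscr X_H$ itself, including its singular cusps.

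**Theorem 1.6** (Theorems 4.3, 5.3, and 5.6). *Let $H\subset \mathrm{GL}_2(\widehat{\mathbb Z})$ be any open subgroup.*

(a) *Over the $n$-ordinary locus, the isomorphisms in $\mathscr X(H)$ between Drinfeld bases are the $H$-equivalences.*

(b) *For every scheme $S$ and every $n$-ordinary $E\in\mathscr X(1)(S)$, the lifts of $E$ to $\mathscr X_H$ are the sections of the categorical quotient of $P_E$ by $H$-equivalence.*

(c) *The stack $\mathscr X_H$ is regular at $n$-ordinary elliptic curves. At a cusp of characteristic $p$ it has a cyclic quotient singularity, whose order $d$ is given by the group-theoretic formula (4.1.1). It is regular there if and only if $d=1$.*

For $H=\Gamma_0(n)$ the formula gives $d=1$, which recovers the regularity at the cusps proved in [Čes17] (Example 4.4).

At supersingular points the results are less explicit. There the divided differences are specified by an integrality condition, not by generators. At a singular supersingular point we describe the points of $\mathscr X(H)$ but not those of $\mathscr X_H$, and we do not classify the $H$ for which such singularities occur.

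**1.7. The method and earlier work.** Reflexive sheaves on a regular surface are locally free. Consequently, the equivalence relation $\mathscr X(n)\times_{\mathscr X_H}\mathscr X(n)$, which need not be flat, becomes a finite flat groupoid when replaced by its reflexive hull. The quotient by this groupoid is $\mathscr X(H)$. No tameness is needed, so the primes $2$ and $3$ cause no trouble.

For tame quotient singularities this construction gives the canonical stack of Vistoli [Vis89], which Satriano [Sat12] extended to linearly reductive quotient singularities; its universal property appears in [FMN10, 4.6]. Extending torsors on regular surfaces by means of reflexive hulls is an idea of Moret-Bailly [MB85]. Our operators are modeled on those of Demazure [Dem73], and our Galois condition on that of Chase and Sweedler [CS69]. The use of partial contractions in Definition 5.2 generalizes the coherence condition of [Čes17, §5.5].

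Other integral models are the regular models for Cartan subgroups of prime level of Edixhoven and Parent [EP24], the semistable models of Weinstein [Wei16], and Temkin's modular blowup of $\mathscr X(p)$ [Tem26]. These add components over the supersingular points. Niles [Nil13] describes some of the classical stacks through twisted curves, and Kondo and Yasuda [KY20] prove regularity for a class of levels in the setting of Drinfeld modules.

**1.8. Reliance on the literature.** Set $V=(\mathbb Z/n\mathbb Z)^2$. We use the following facts.

- **(F1)** The stack $\mathscr X(n)$ parametrizes pairs $(E,\alpha)$, where the degenerate geometric fibers of $E$ are $n$-gons and $\alpha\colon V\to E^{\mathrm{sm}}$ is a Drinfeld basis of $E^{\mathrm{sm}}[n]$. It is regular, is finite locally free over $\mathscr X(1)$, and equals $\mathscr X_{\Gamma(n)}$ ([KM85, 5.1.1], [Con07], [Čes17, 4.3.4–4.3.5]).

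- **(F2)** The stack $\overline{\mathscr Ell}_w$ of generalized elliptic curves with $w$-gon degenerate fibers is algebraic with finite diagonal, and is Deligne–Mumford over $\mathbb Q$. For $w\mid n$ there is a contraction $c_w\colon\overline{\mathscr Ell}_n\to\overline{\mathscr Ell}_w$. The group $c_w(E)^{\mathrm{sm}}$ is open in $E^{\mathrm{sm}}$, and the ideal of the degeneracy locus of $c_w(E)$ is the $(n/w)$-th power of that of $E$. The automorphism group of the standard $n$-gon is $\mu_n\times\{\pm1\}$, where $\xi\in\mu_n$ scales the $j$-th component by $\xi^j$ ([Čes17, 2.1.6, 3.1.6, 3.2.1, 3.2.5]).

- **(F3)** The Tate curve makes $\mathbb Z[[q]]$ an étale cover of the completion of $\mathscr X(1)$ along the cusp. The pullback of $\mathscr X(n)$ to $\mathbb Z[[q]]$ is a disjoint union of copies of $\operatorname{Spec}\mathbb Z[\zeta][[t]]$, where $\zeta$ is a primitive $n$-th root of unity and $t^n=q$. On each copy, $\alpha(e_1)=\zeta$ and $\alpha(e_2)=t$ for a suitable basis $e_1,e_2$ of $V$ ([DR73, VII.§§1–2]). By (F2), the degeneracy locus of the universal curve on $\mathscr X(n)$ is cut out by $t$.

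**1.9. Notation and conventions.** We follow [SP] for algebraic stacks. A morphism is *quasi-finite* if it is of finite type and its fibers are discrete. The group $\operatorname{Aut}(V)$ acts on Drinfeld bases on the right, by precomposition. We write $\mathscr Y(1)\subset\mathscr X(1)$ for the elliptic curve locus. In characteristic $p$ we write $n=p^rn'$ with $p\nmid n'$, and in characteristic $0$ we set $p^r=1$.

## 2. Regular quotients of regular surfaces

In this chapter we attach a regular stack to a finite group action on a regular surface and describe its points. Throughout, $T$ is a regular Noetherian Deligne–Mumford stack of dimension at most $2$. An open $U\subset T$ is *large* if it contains all points of codimension at most $1$. All constructions are étale local on $T$, so in the proofs we take $T$ to be an affine scheme.

**Lemma 2.1.** *Let $U\subset T$ be large.*

(a) *If $\mathscr M$ is a $T$-flat algebraic stack and $\mathscr M'\to\mathscr M$ is affine, then every section over $\mathscr M_U$ extends uniquely over $\mathscr M$.*

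(b) *If $\mathscr M$ is a regular algebraic stack that is flat and quasi-finite over $T$, then restriction to $\mathscr M_U$ is an equivalence on vector bundles, and hence on finite locally free covers.*

(c) *Let $X\to T$ be finite locally free, and let $\mathscr F$ be a coherent sheaf on a locally Noetherian algebraic stack over $X$. If $\mathscr F$ is $T$-flat, then it is $X$-flat above every regular point of $X$.*

*Proof.* (a) Let $j$ be the inclusion of $U$. Then $j_*\mathscr O_U=\mathscr O_T$, and this equality survives flat base change.

(b) Full faithfulness follows from (a). Let $\mathscr V$ be a vector bundle on $\mathscr M_U$, and let $M\to\mathscr M$ be a smooth atlas. The pullback of $j_*\mathscr V$ to the regular scheme $M$ is coherent and reflexive, so it is free at the points of codimension at most $2$. Freeness at a point of $M$ depends only on its image in $\mathscr M$. Each point of $\mathscr M$ is open in its fiber over $T$, so it is the image of a generic point of a fiber of $M\to T$. By flatness, such a point has codimension at most $2$. Thus $j_*\mathscr V$ is a vector bundle.

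(c) Let $A\to B$ be the local rings of $T$ and $X$, with residue fields $k_A$ and $k_B$, and let $F$ be a stalk of $\mathscr F$ on an atlas. For $i>0$ we have
$$\operatorname{Tor}^B_i(B\otimes_Ak_A,F)=\operatorname{Tor}^A_i(k_A,F)=0.$$
Suppose that $\operatorname{Tor}_i^B(k_B,F)\neq0$ for some $i>0$. Since $B$ is regular, we may take $i$ maximal, and then $\operatorname{Tor}^B_i(-,F)$ is left exact on modules of finite length. This is impossible because $k_B$ embeds in the Artinian ring $B\otimes_Ak_A$. The local criterion for flatness concludes the proof. ∎

**2.2. The setup.** Let $X=\operatorname{Spec}\mathscr B$ be regular and finite locally free over $T$. Let a finite group $G$ act on $X$ over $T$, freely over a dense open of $T$, and set $Y=\operatorname{Spec}\mathscr B^G$. Then $Y$ is normal. It is finite locally free over $T$, because $\mathscr B^G$ is the kernel of a map of vector bundles.

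By Lemma 2.1 (c) and flat descent of regularity, $X\to Y$ is flat exactly over the regular points of $Y$. The remaining points form a closed set of codimension $2$. We let $U$ be the complement of its image in $T$; it is large.

**2.3. The groupoid $R$.** By Lemma 2.1 (b), $(X\times_YX)_U$ extends uniquely to a finite locally free $R\to T$. By Lemma 2.1 (a), the two projections extend to maps
$$\pi_1,\pi_2\colon R\to X.$$
By Lemma 2.1 (c), they are finite locally free, and their rank is $\#G$. Hence $R\times_XR$ and $R\times_XR\times_XR$ are $T$-flat. Lemma 2.1 (a) therefore extends the identity, the inverse, the composition, and the relations among them. So $R\rightrightarrows X$ is a finite locally free groupoid, and we set
$$\mathscr Q=[X/R].$$

The graph of each $g\in G$ likewise extends to a section $\sigma_g$ of $\pi_1$. Generically $R$ is the disjoint union of these sections, so by flatness $R$ is reduced and is their union. In particular, the equalizer of $\pi_1^*$ and $\pi_2^*$ is $\mathscr B^G$, and we obtain a map $\mathscr Q\to Y$.

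The construction commutes with every flat base change $T'\to T$ for which $T'$ and $X_{T'}$ are regular of dimension at most $2$. It also commutes with passage to a connected component of $Y$.

**Theorem 2.4.**

(a) *The stack $\mathscr Q$ is algebraic and regular. It is proper, flat, and quasi-finite over $T$, with finite diagonal. The map $X\to\mathscr Q$ is finite locally free of rank $\#G$.*

(b) *For a point $y\in Y$, the following are equivalent:*

- (i) *$Y$ is regular at $y$;*
- (ii) *$\mathscr Q\to Y$ is an isomorphism over a neighborhood of $y$;*
- (iii) *$X\to Y$ has a section over an fppf cover of a neighborhood of $y$;*
- (iv) *$R\to X\times_YX$ is a closed immersion over a neighborhood of $y$.*

(c) *Let $\mathscr M$ be a regular algebraic stack that is flat and quasi-finite over $T$. Every $T$-morphism $\mathscr M\to Y$ lifts to $\mathscr Q$, uniquely up to a unique isomorphism, and the lift is flat.*

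(d) *Suppose in addition that $\mathscr M$ is proper over $T$ with finite diagonal. Then every isomorphism between $\mathscr M$ and $Y$ over a large open of $T$ extends to an isomorphism $\mathscr M\cong\mathscr Q$.*

*Proof.* (a) The quotient by a flat, finitely presented groupoid is algebraic [SP, 06FI], and $X\times_{\mathscr Q}X=R$. So $X\to\mathscr Q$ is finite locally free of rank $\#G$. The diagonal is finite because $R\to X\times_TX$ is. The other properties descend from $X$.

(b) Over the regular locus of $Y$, both $R$ and $X\times_YX$ are $T$-flat and affine over $Y$, and they agree over $U$. By Lemma 2.1 (a) they coincide there. Hence (i) implies (ii), and clearly (ii) implies (iii) and (iv).

The quotient of an affine scheme by a finite locally free equivalence relation is the spectrum of the ring of invariants [SGA3, V, 4.1]. So (iv) implies (ii).

Finally, assume (iii), and let $C$ be the local ring of $y$, with residue field $k$. There is a flat local map $C\to C'$ that factors through a local ring $B$ of $X$. The injection
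$$\operatorname{Tor}_3^C(k,k)\hookrightarrow\operatorname{Tor}_3^C(k,k)\otimes_CC'=\operatorname{Tor}^{C'}_3(k\otimes_CC',\,k\otimes_CC')$$
factors through $\operatorname{Tor}^B_3(k\otimes_CB,\,k\otimes_CB)$. This group vanishes because $B$ is regular of dimension at most $2$. So $k$ has finite projective dimension, and $C$ is regular.

(c) Over $U$ the lift exists and corresponds to the $R$-torsor $\mathscr M_U\times_YX$. By Lemma 2.1 (b), this torsor extends to a finite locally free $Z\to\mathscr M$. By Lemma 2.1 (a), the map to $X$, the action of $R$, and the isomorphism $Z\times_XR\cong Z\times_{\mathscr M}Z$ all extend. So $Z$ is an $R$-torsor and defines the lift.

Uniqueness follows from Lemma 2.1 (a), because $\mathscr Q$ has affine diagonal. The base change of the lift to $X$ is $Z\to X$, which is flat by Lemma 2.1 (c).

(d) The given isomorphism extends to a map $\mathscr M\to Y$ by Lemma 2.1 (a), and so to a flat map $\mathscr M\to\mathscr Q$ by (c). The diagonal $\mathscr M\to\mathscr M\times_{\mathscr Q}\mathscr M$ is a finite map between $T$-flat stacks and is an isomorphism over a large open. By Lemma 2.1 (a) it is an isomorphism. Hence $\mathscr M\to\mathscr Q$ is a flat, finitely presented monomorphism, that is, an open immersion. It is also proper with dense image, so it is an isomorphism. ∎

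**2.5. Divided differences.** Let $\mathscr D\subset\mathscr End_{\mathscr O_T}(\mathscr B)$ be the subalgebra of operators that generically have the form $\sum_{g\in G}b_g\,g$. It contains $\mathscr B$ and $G$, and we view it as a left $\mathscr B$-module.

By Galois theory, $\mathscr D=\mathscr End_{\mathscr B^G}(\mathscr B)$. This is the kernel of a map of vector bundles on $T$, so it is a vector bundle. Over $U$, the pairing $\langle\theta,b\otimes b'\rangle=b\,\theta(b')$ identifies $\mathscr D$ with the dual of $\mathscr B\otimes_{\mathscr B^G}\mathscr B$. Lemma 2.1 (b) then gives
$$\mathscr D=\mathscr Hom_{\mathscr B}(\pi_{1*}\mathscr O_R,\mathscr B).\tag{2.5.1}$$

Composition in $\mathscr D$ is dual to composition in $R$, as one checks generically. Multiplication in $\mathscr O_R$ is dual to the unique $\mathscr B$-linear map
$$\mathscr D\to\mathscr D\otimes_{\mathscr B}\mathscr D,\qquad \theta\mapsto\textstyle\sum\theta'\otimes\theta'',$$
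that sends each $g\in G$ to $g\otimes g$.

**Proposition 2.6.** *For a $T$-scheme $S$, the groupoid of $T$-morphisms $S\to\mathscr Q$ is the groupoid of commutative $\mathscr B_S$-algebras $\mathscr A$ that are locally free of rank $\#G$ over $\mathscr O_S$ and carry an action of $\mathscr D_S$, extending that of $\mathscr B_S$, such that:*

1. *the map $\mathscr B_S\to\mathscr A$ is $\mathscr D_S$-linear;*
2. *the Leibniz rule $\theta(a_1a_2)=\sum\theta'(a_1)\theta''(a_2)$ holds;*
3. *the map $\mathscr A\otimes_{\mathscr B_S}\mathscr D_S\to\mathscr End_{\mathscr O_S}(\mathscr A)$ is an isomorphism.*

*Proof.* Set $Z=\operatorname{Spec}\mathscr A$. By (2.5.1), an action of $\mathscr D_S$ extending that of $\mathscr B_S$ is the same as a counital and coassociative coaction
$$\rho\colon\mathscr A\to\mathscr Hom_{\mathscr B_S}(\mathscr D_S,\mathscr A)=\mathscr A\otimes_{\mathscr B,\pi_1^*}\mathscr O_R,\qquad \rho(a)(\theta)=\theta(a).$$
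Conditions 1 and 2 say that $\rho$ is a ring homomorphism over $\pi_2^*$, that is, an action $Z\times_XR\to Z$. The map in condition 3 is $\mathscr A$-dual to the map of algebras that defines $Z\times_XR\to Z\times_SZ$. So the three conditions say exactly that $Z\to S$ is an $R$-torsor. Such torsors are the $S$-points of $[X/R]$. ∎

The next proposition refines Serre's theorem [Ser68] that a regular quotient requires generation by reflections.

**Proposition 2.7.** *Let $x$ be a point in a geometric fiber of $X\to T$, with stabilizer $G_x$. Let $G_x^{\mathrm{refl}}\subset G_x$ be generated by the elements whose fixed locus in the strict Henselization $S_0$ of $X$ at $x$ has codimension $1$. Then the automorphism group scheme of $x$ in the fiber of $\mathscr Q\to T$ has component group $G_x/G_x^{\mathrm{refl}}$.*

*Proof.* Since $R$ is the union of the $\sigma_g$, the group $G_x$ surjects onto the component group. The kernel consists of those $g$ for which $\sigma_g$ lies in the same connected component of $R\times_{\pi_1,X}S_0$ as $\sigma_1$. This component is local and Cohen–Macaulay, so it is connected in codimension $1$ [Har62]. Over $U$ we have $R=X\times_YX$, so distinct $\sigma_g$ and $\sigma_{g'}$ meet in codimension $1$ exactly when the fixed locus of $g'g^{-1}$ has codimension $1$. Hence the kernel is $G_x^{\mathrm{refl}}$. ∎

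## 3. Drinfeld $H$-structures

We now apply Chapter 2 with $T=\mathscr X(1)$, $X=\mathscr X(n)=\operatorname{Spec}\mathscr B$, and $G=\overline H$. The hypotheses of §2.2 hold by (F1). The stack $Y$ is normal and finite over $\mathscr X(1)$ and generically parametrizes level $H$ structures, so $Y=\mathscr X_H$.

**3.1. The sheaf $\mathscr D_H$.** Write $\mathscr D_H$ for the algebra of §2.5. Over $\mathscr Y(1)_{\mathbb Z[1/n]}$ it is the twisted group algebra $\bigoplus_{h\in\overline H}\mathscr B\,h$. A section of the latter extends to $\mathscr D_H$ exactly when it preserves $\mathscr B$ at the generic point of the cusp and at the generic points of the fibers above the primes dividing $n$. The Tate curve passes through all these points, so this is an integrality condition on $q$-expansions. A typical section is $(h-1)/f$, where $f=0$ is a divisor contained in the fixed locus of $h$.

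**Definition 3.2.** Let $E\to S$ be a generalized elliptic curve with integral geometric fibers. A *Drinfeld $H$-structure* on $E$ consists of

- a finite locally free $S$-scheme $Z$ of rank $\#\overline H$;
- an $S$-morphism $Z\to P_E$, that is, a Drinfeld basis on a generalized elliptic curve over $Z$ that has $n$-gon degenerate fibers and contracts to $E_Z$;
- an action of $(\mathscr D_H)_S$ on $\mathscr O_Z$ that extends the action of $\mathscr O_{P_E}$ and satisfies conditions 1–3 of Proposition 2.6.

We let $\mathscr X(H)$ be the stack of such $E$ equipped with a Drinfeld $H$-structure.

For an elliptic curve over a $\mathbb Z[\frac1n]$-scheme, this is an $\overline H$-torsor with an equivariant map to $\operatorname{Isom}(V,E[n])$, which is a level $H$ structure in the usual sense.

**Theorem 3.3.** *Parts (a), (b), and (c) of Theorem 1.4 hold, and $\mathscr X(H)$ does not depend on $n$. For open $H'\subset H$, the map $\mathscr X_{H'}\to\mathscr X_H$ lifts uniquely to a proper, flat, quasi-finite map $\mathscr X(H')\to\mathscr X(H)$.*

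*Proof.* By Proposition 2.6 we have $\mathscr X(H)=\mathscr Q$. So Theorem 1.4 (a), (b), and (c) are Theorem 2.4 (a), (b), and (d). The characterization in (c) does not mention $n$. The transition map exists and is flat by Theorem 2.4 (c). It is proper and quasi-finite because both stacks are so over $\mathscr X(1)$. ∎

At regular points the divided differences are a condition rather than an additional structure.

**Corollary 3.4.** *Let $E\in\mathscr X(1)(S)$, and suppose that $\mathscr X_H$ is regular above the image of $S$. Then the lifts of $E$ to $\mathscr X_H$ are the closed subschemes $Z\subset P_E$ that are finite locally free of rank $\#\overline H$ over $S$ and whose ideal is stable under $(\mathscr D_H)_S$.*

*Proof.* A lift gives such a subscheme, namely $\mathscr X(n)\times_{\mathscr X_H}S$. Conversely, for such a $Z$ the algebra $\mathscr O_Z$ inherits conditions 1 and 2 from $\mathscr O_{P_E}$. By Theorem 2.4 (b), the resulting map $Z\times_XR\to Z\times_SZ$ is a closed immersion. Both sides are locally free of the same rank over $Z$, so it is an isomorphism, which is condition 3. ∎

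We turn to Hecke correspondences.

**Theorem 3.5.** *Let $g\in\mathrm{GL}_2(\mathbb A_f)$ satisfy $g^{-1}Hg\subset\mathrm{GL}_2(\widehat{\mathbb Z})$. The usual isomorphism between the elliptic curve loci over $\mathbb Q$ extends to an isomorphism $\mathscr X(H)\cong\mathscr X(g^{-1}Hg)$. Consequently, for every $g\in\mathrm{GL}_2(\mathbb A_f)$, both maps in the Hecke correspondence*
$$\mathscr X(H)\leftarrow\mathscr X(H\cap gHg^{-1})\to\mathscr X(H)$$
*exist over $\mathbb Z$ and are proper, flat, and quasi-finite.*

*Proof.* The second assertion follows from the first and Theorem 3.3. The first is clear for $g\in\mathbb Q^\times\mathrm{GL}_2(\widehat{\mathbb Z})$. By elementary divisors, we may therefore assume that $g=\operatorname{diag}(N^{-1},1)$, in which case $H\subset\Gamma_0(N)$.

For $(E,\alpha)$ in $\mathscr X(N)$, let $K\subset E^{\mathrm{sm}}$ be the cyclic subgroup generated by the first basis vector. The quotient $E/K$ is a generalized elliptic curve with smooth locus $E^{\mathrm{sm}}/K$ [Čes17, 2.2.4, 4.2.5]. This gives a map
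$$\tilde\tau\colon\mathscr X(N)\to\mathscr X(1),\qquad (E,\alpha)\mapsto c_1(E/K).$$
We will use the following observation over an algebraically closed field.

(∗) An automorphism of $E$ that preserves $K$ is trivial on $c_1(E)$ if and only if it is trivial on $c_1(E/K)$.

Indeed, the identity components of the two smooth loci are isogenous.

The stack $\mathscr X_0(N)$ is regular [Čes17, 5.13], so it is the quotient of $\mathscr X(N)$ by the groupoid $R$ attached to $\Gamma_0(N)$. Each $\sigma_h$ lifts tautologically to $\operatorname{Isom}(\tilde\tau\pi_1,\tilde\tau\pi_2)$, which is finite and unramified over $R$. By (∗), two of these lifts agree at every geometric point where the $\sigma_h$ themselves agree. So the union of the lifts is finite, unramified, radicial, and surjective over the reduced stack $R$. It is therefore a section. The cocycle condition holds generically, hence everywhere, and $\tilde\tau$ descends to
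$$\tau\colon\mathscr X_0(N)\to\mathscr X(1).$$

The map $\tau$ is proper. It is representable by (∗), because the structure map of $\mathscr X_0(N)$ is representable and every geometric point of $R$ lies on some $\sigma_h$. It is quasi-finite because over an algebraically closed field there are finitely many cusps, and finitely many curves $N$-isogenous to a given one. Hence $\tau$ is finite.

The composite $\mathscr X_H\to\mathscr X_0(N)\xrightarrow{\tau}\mathscr X(1)$ is thus finite with normal source, so it identifies $\mathscr X_H$ with $\mathscr X_{g^{-1}Hg}$. The induced map $\mathscr X(n)\to\mathscr X(1)$ is finite between regular stacks of pure dimension $2$, so it is flat. Hence the induced map $\mathscr X(H)\to\mathscr X(1)$ is flat too, and Theorem 2.4 (d) gives the desired isomorphism. ∎

## 4. The singularities of $\mathscr X_H$

In this chapter we compute $\mathscr X_H$ and $\mathscr X(H)$ at every cusp, and then examine the supersingular points.

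**4.1. The invariants of a cusp.** Let $(E,\alpha)$ be a degenerate geometric point of $\mathscr X(n)$. Let $L\subset V$ be the preimage of the identity component of $E^{\mathrm{sm}}$. Let $I_0\subset\overline H$ be the subgroup that acts trivially on $L$ and on $V/L$, and set
$$m=\#I_0,\qquad w=n/m.$$
In the basis of (F3) we have $L=\langle e_1\rangle$ and $V^{I_0}=L+mV$.

Now suppose that the point is defined over $\overline{\mathbb F}_p$. Let $I\subset\overline H$ be the subgroup of elements $(a,b)$ of the form
$$e_1\mapsto ae_1,\qquad e_2\mapsto e_2+be_1,\qquad a\equiv1\bmod n'.$$
Via $a$, the quotient $\Delta=I/I_0$ is a subgroup of $(\mathbb Z/p^r\mathbb Z)^\times$. We set
$$d=[\,V^{I_0}:V^I+L\,].\tag{4.1.1}$$

The map $(a,b)\mapsto mb$ is a cocycle on $\Delta$. A vector $jme_2-ce_1$ is fixed by $I$ exactly when $jmb=(a-1)c$ on $I$. Hence $d$ is the order of the class of this cocycle in $H^1(\Delta,\mathbb Z/n\mathbb Z)$. The following standard computation controls the $p$-part of that group.

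**Lemma 4.2.** *Let $\Delta\subset(\mathbb Z/p^r\mathbb Z)^\times$. Then $H^1(\Delta,\mathbb Z/p^r\mathbb Z)=0$ unless $p=2$ and $\Delta=\{a\equiv\pm1\bmod2^\kappa\}$ for some $2\le\kappa\le r$. In that case the group has order $2$. Its nonzero class is represented by the cocycle that takes the value $0$ for $a\equiv1$ and the value $-2^{r-\kappa}$ for $a\equiv-1$.*

*Proof.* A cocycle $z$ satisfies $(a-1)z(a')=(a'-1)z(a)$, so it is a coboundary if some $a-1$ is a unit.

Next let $\Delta=\Delta_\kappa=\{a\equiv1\bmod p^\kappa\}$, with $\kappa\ge1$, and $\kappa\ge2$ if $p=2$. This group is cyclic. For a generator $a$, the element $a-1$ has valuation $\kappa$ and the norm has valuation $r-\kappa$. So $H^1=0$.

In the remaining nontrivial case, $p=2$ and $\Delta$ contains some $\Delta_\kappa$ with index $2$, the other coset being $-1$ modulo $4$. By inflation–restriction,
$$H^1(\Delta,\mathbb Z/2^r\mathbb Z)=H^1(\mathbb Z/2\mathbb Z,\,2^{r-\kappa}\mathbb Z/2^r\mathbb Z).$$
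The generator acts on this copy of $\mathbb Z/2^\kappa\mathbb Z$ by $a=-1$ or, if $\kappa\ge3$, possibly by $a=-1+2^{\kappa-1}$. The group $\ker(a+1)/\operatorname{im}(a-1)$ has order $2$ in the first case and is zero in the second. ∎

Set $W=W(\overline{\mathbb F}_p)$ and $\mathcal O=W[\zeta_{p^r}]$, and let $\varpi$ be a uniformizer of $\mathcal O'=\mathcal O^\Delta$.

**Theorem 4.3.** *Let $C$ be the completed strict local ring of $\mathscr X_H$ at the image of the cusp $(E,\alpha)$, and consider the regular ring*
$$B=\mathcal O'[[z_1,z_2]]/(z_1^d-\varpi).$$
*There is an integer $\nu$ prime to $d$ such that, for the action of $\mu_d$ with weights $(1,-\nu)$,*
$$C\cong B^{\mu_d}\qquad\text{and}\qquad\mathscr X(H)\times_{\mathscr X_H}\operatorname{Spec}C\cong[\operatorname{Spec}B/\mu_d].$$
*In particular, $\mathscr X_H$ is regular at this cusp if and only if $d=1$. The integer $d$ divides $p-1$ if $p$ is odd, and divides $2$ if $p=2$.*

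*Proof.* By (F3) we have $C=\mathcal O[[t]]^I$, where $(a,b)$ acts by $\zeta\mapsto\zeta^a$ and $t\mapsto\zeta^bt$. Taking $I_0$-invariants first gives $C=\mathcal O[[t^m]]^\Delta$.

The group $\Delta$ scales $t^m$ by the cocycle $\zeta^{mb}$. By Hilbert's Theorem 90, there is a nonzero $u\in\operatorname{Frac}\mathcal O$ such that $y=ut^m$ is invariant. Normalize the valuation by $v(\varpi)=1$. Then the denominator of $v(u)$ is the order of the cocycle in $H^1(\Delta,\mathcal O^\times)$.

We claim that $H^1(\Delta,\mu_n)\to H^1(\Delta,\mathcal O^\times)$ is injective. For the prime-to-$p$ part, this follows by reduction to $\overline{\mathbb F}_p^\times$, on which $\Delta$ acts trivially. For the $p$-part, we only need to consider the exceptional class of Lemma 4.2. It is represented by $\sigma\mapsto\sigma(1+\xi)/(1+\xi)$, where $\xi$ is a primitive $2^\kappa$-th root of unity. It remains nonzero because $v(1+\xi)=\frac12$.

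It follows that $v(u)=\nu/d$ in lowest terms, and so
$$C=\Big\{\sum_{i\ge0}a_iy^i\ :\ a_i\in\operatorname{Frac}\mathcal O',\ \ v(a_i)+i\nu/d\ge0\Big\}.$$
The substitution $y=z_1^\nu z_2$ identifies this ring with $B^{\mu_d}$.

The ring $B$ is finite and flat over $W[[q]]$. Both weights are prime to $d$, so $\mu_d$ acts freely away from the closed point. Theorem 2.4 (d), applied over $W[[q]]$, now gives the second isomorphism. The regularity criterion follows from Theorem 2.4 (b). The divisibility follows from Lemma 4.2 and the decomposition
$$H^1(\Delta,\mathbb Z/n\mathbb Z)=\operatorname{Hom}(\Delta,\mathbb Z/n'\mathbb Z)\oplus H^1(\Delta,\mathbb Z/p^r\mathbb Z).\qquad ∎$$

**Example 4.4.** Let $H=\Gamma_0(n)$, so that $\overline H$ is the stabilizer of a cyclic subgroup $K\subset V$ of order $n$. Set $k=\#(K\cap L)$. The image of $K$ in $V/L$ is $k(V/L)$. So $(1,b)$ preserves $K$ exactly when $k^2b=0$, and $m=\gcd(k^2,n)$. For $h\in I$ we have $(h-1)K\subset K\cap L$, so $I$ fixes $kK$ pointwise. The image of $kK$ in $V/L$ is $k^2(V/L)=m(V/L)$. Hence $d=1$.

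**Example 4.5.** Let $H$ be the group of §1.2. For $p=37$, it is the adelic Galois image of the curve $y^2+y=x^3-x$ [Ser72, §5.5]. Here $n=2p$, and $I$ consists of the $(a,b)$ with $(-1)^b=\left(\frac ap\right)$. So $m=p$, $\Delta=\mathbb F_p^\times$, and $d=2$. One finds that $C\cong W[[q,y]]/(y^2-pq)$.

At a supersingular point we can determine the étale part of the new automorphisms.

**Proposition 4.6.** *Let $p\mid n$ and set $\overline H_p=\overline H\cap\mathrm{GL}_2(\mathbb Z/p^r\mathbb Z)$. At a supersingular point of characteristic $p$, the automorphism group scheme of $\mathscr X(H)$ relative to $\mathscr X(1)$ has component group*
$$\overline H_p\big/\big\langle h\in\overline H_p : (h-1)V\text{ is cyclic}\big\rangle.$$

*Proof.* We apply Proposition 2.7. The stabilizer of the point is $\overline H_p$. A nontrivial $h$ can fix a point $(E,\alpha)$ of codimension $1$ in the strict Henselization only if $E$ is ordinary of characteristic $p$. It does so exactly when $(h-1)V$ lies in $\ker\alpha$, which is cyclic of order $p^r$. The group $\mathrm{GL}_2(\mathbb Z/p^r\mathbb Z)$ acts on the strict Henselization and permutes the cyclic subgroups of order $p^r$ transitively, so each of them occurs as such a kernel. Finally, every cyclic $p$-subgroup of $V$ lies in one of them. ∎

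**Example 4.7.** Let $\overline H\subset\mathrm{GL}_2(\mathbb Z/p^r\mathbb Z)$ be a nonsplit Cartan subgroup. For $h\ne1$ the group $(h-1)V$ is not cyclic, so $\overline H$ acts freely over the $p$-ordinary locus of $\mathscr X(1)$. Hence $\mathscr X(H)=[\mathscr X(p^r)/\overline H]$. This stack is not tame over $\mathscr X(1)$ when $r\ge2$.

**Example 4.8.** Let $H=\{h\in\Gamma_0(p):\det h\equiv1\bmod p^2\}$. The stack $\mathscr X_0(p)$ is regular and semistable [DR73, V.§1], so $\mathscr X_0(p)\otimes\mathbb Z[\zeta_{p^2}]$ is normal and equals $\mathscr X_H$. Let $\lambda$ be a uniformizer of $\mathcal O=W[\zeta_{p^2}]$, and set $e=p(p-1)$. At a supersingular point, the completed strict local ring of $\mathscr X_H$ is
$$\mathcal O[[x,y]]/(xy-\lambda^e)=\big(\mathcal O[[x',y']]/(x'y'-\lambda)\big)^{\mu_e}.$$
The ring in parentheses is regular, and $\mu_e$ acts freely away from its closed point. By Theorem 2.4 (d), the relative automorphism group scheme of $\mathscr X(H)$ at this point is $\mu_e$, which is not reduced. By uniqueness, no Deligne–Mumford stack has the properties in Theorem 1.4 (c).

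## 5. A modular description away from the supersingular points

Our aim in this chapter is to describe the groupoid $R$ over the $n$-ordinary locus without divided differences, and to deduce the functor of points of $\mathscr X_H$ there.

**5.1. The data attached to a geometric point.** Let $(E,\alpha)$ be an $n$-ordinary geometric point of $\mathscr X(n)$. If $E$ is degenerate, let $m$ and $w$ be as in §4.1 and set $V'=L+mV$. If $E$ is smooth, set $m=1$, $w=n$, and $V'=V$. In both cases $V'$ is the set of $v$ with $\alpha(v)\in c_w(E)^{\mathrm{sm}}$.

Let $J$ be the group of $h\in\overline H$ such that $\alpha h=i\alpha$ for some automorphism $i$ of $E$ that is trivial on $c_w(E)$. For $h\in J$, the group $(h-1)V'$ lies in $\ker\alpha$, which is cyclic of order $p^r$. Let $\overline J$ be the image of $J$ in $\operatorname{Aut}(V')$. The kernel of $J\to\overline J$ is trivial if $E$ is smooth, and by (F2) it is $I_0$ if $E$ is degenerate. Thus
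$$\#J=m\cdot\#\overline J.\tag{5.1.1}$$

**Definition 5.2.** Let $S$ be a strictly Henselian local scheme with geometric closed point $s$. Let $(E,\alpha)$ and $(E',\beta)$ be objects of $\mathscr X(n)(S)$ with $E_s$ $n$-ordinary, and let $w$, $V'$, and $J$ be attached to $(E,\alpha)_s$. An *$H$-equivalence* from $(E,\alpha)$ to $(E',\beta)$ is an isomorphism
$$\iota\colon c_w(E)\xrightarrow{\sim}c_w(E')$$
such that, for some $h\in\overline H$,

- (i) $\iota_s$ is induced by an isomorphism $(E,\alpha)_s\cong(E',\beta h)_s$; and
- (ii) for every $J$-orbit $\Omega\subset V'$, there is an equality of Cartier divisors
$$\iota\Big(\sum_{v\in\Omega}[\alpha(v)]\Big)=\sum_{v\in\Omega}[\beta h(v)].$$

**Theorem 5.3.** *The isomorphisms between the images of $(E,\alpha)$ and $(E',\beta)$ in $\mathscr X(H)(S)$ are naturally in bijection with the $H$-equivalences from $(E,\alpha)$ to $(E',\beta)$.*

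The main point is that the equations in (ii) cut out a flat scheme. This will follow from a length estimate.

**Lemma 5.4.** *In the setting of §5.1, let $k$ be the base field and let $M$ be the $p$-primary part of $V'$, which is zero in characteristic $0$. The local algebra*
$$\Lambda=k[M]\big/\big(([v]-1)^{\#Jv}:v\in M\big)$$
*has dimension at most $\#\overline J$.*

*Proof.* We may assume that $p^r>1$. Choose a generator $\varepsilon$ of $\ker\alpha$ and an $f_0\in M$ that generates $M/\ker\alpha$. The elements of $\overline J$ have the form
$$\varepsilon\mapsto a\varepsilon,\qquad f_0\mapsto f_0+b\varepsilon.$$
Let $\Delta'$ be the group of the $a$ that occur, and let $m_0$ be the number of elements with $a=1$. Then $\#\overline J=m_0\cdot\#\Delta'$, and $m_0b$ is a cocycle on $\Delta'$.

Suppose that this cocycle is a coboundary. Then some $f=m_0f_0-c\varepsilon$ is fixed by $J$. In $\Lambda$ we have
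$$([\varepsilon]-1)^{\#\Delta'}=0,\qquad[f_0]^{m_0}=[\varepsilon]^c,$$
so $\Lambda$ is spanned by $m_0\cdot\#\Delta'$ monomials.

Otherwise we are in the exceptional case of Lemma 4.2. Set $\ell=2^{r-\kappa}=\frac12\#\Delta'$. Some $f=m_0f_0-c\varepsilon$ has the orbit $\{f,f-\ell\varepsilon\}$, so $2f-\ell\varepsilon$ is fixed. In $\Lambda$ we have
$$([f]-1)^2=0,\qquad[\varepsilon]^\ell=[f]^2,\qquad[f_0]^{m_0}=[f][\varepsilon]^c,$$
so $\Lambda$ is spanned by $2\ell m_0=m_0\cdot\#\Delta'$ monomials. ∎

*Proof of Theorem 5.3.* The object $(E,\alpha)$ is pulled back from the strict Henselization $S_0$ of $\mathscr X(n)$ at $s$, which is regular. We use the same notation for the universal object over $S_0$. Set
$$P=\mathscr X(n)\times_{\mathscr X(1)}S_0,\qquad Q=\mathscr X(n)\times_{\overline{\mathscr Ell}_w}S_0.$$
By (F1) and (F2), these are finite $S_0$-schemes, and there is a map $Q\to P$. The scheme $Q$ parametrizes triples $(E',\beta,\iota)$ with $\iota\colon c_w(E)\cong c_w(E')$. It has the sections $s_h=(E,\alpha h,\mathrm{id})$ for $h\in\overline H$, which are generically distinct.

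Let $Q^0$ be the connected component that contains $s_1$. It contains $s_h$ exactly when $h\in J$, and condition (i) with $h=1$ says that a triple lies in $Q^0$. Condition (ii) with $h=1$ defines a closed subscheme $N\subset Q^0$ [KM85, 1.3.5]. It contains the $s_h$ with $h\in J$.

*Step 1. The geometric closed fiber $N_s$ has length at most $\#J$.* On $N_s$, the formula
$$\delta(v)=\iota^{-1}\beta(v)-\alpha(v)$$
defines a homomorphism from $V'$ to the identity component of $c_w(E_s)^{\mathrm{sm}}[n]$, which is isomorphic to $\mu_{p^r}$. Since $\alpha_s$ is constant on $Jv$, condition (ii) shows that $\delta(v)$ lies in the divisor $\#Jv\cdot[0]$. Thus $\delta$ defines a map $N_s\to\operatorname{Spec}\Lambda$. By Lemma 5.4, (5.1.1), and Nakayama's lemma, it suffices to show that the closed fiber $F$ of this map has length at most $m$. On $F$ we have $\beta=\iota\alpha$ on $V'$.

If $E_s$ is smooth, then $V'=V$ and $F$ is a reduced point.

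Suppose that $E_s$ is degenerate. An automorphism of a base change of $c_w(E_s)$ that is trivial on the identity component and fixes $\alpha(V')$ is trivial, because $\alpha(V')$ meets every component. So the finite map $F\to P_s$ is a monomorphism, and hence a closed immersion. By (F3), $F$ is therefore a closed subscheme of
$$\operatorname{Spec}k[\zeta,t]/(\Phi_n(\zeta),\,t^n),$$
where $\Phi_n$ is the cyclotomic polynomial. On $F$, the coordinate $\zeta$ of $\beta(e_1)$ is constant. Moreover, $c_w(E')$ is a constant $w$-gon, so the ideal of its degeneracy locus vanishes. By (F2) this ideal is $(t^m)$. Hence $F$ has length at most $m$.

*Step 2. The scheme $N$ is free of rank $\#J$ over $S_0$.* By Step 1, its coordinate ring is generated as a module by $\#J$ elements. Its generic rank is at least $\#J$, because it contains $\#J$ generically distinct sections. Since $S_0$ is integral, the claim follows.

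In particular, $N$ is the union of these sections. So the union $Z\subset Q$ of all the $s_h$ is a disjoint union of $\overline H$-translates of $N$, and it is free of rank $\#\overline H$. An $S$-point $(E',\beta,\iota)$ of $Q$ lies in $Z$ exactly when $\iota$ is an $H$-equivalence.

*Step 3. The map $Z\to P$ is a closed immersion over a large open of $S_0$.* Away from the degeneracy locus we have $Q=P$. So it suffices to consider a geometric generic point $\eta$ of that locus. It has characteristic $0$, and its subgroup $L$ is the same as that of $s$. By (F2), the map $Q_\eta\to P_\eta$ is unramified, so we only need injectivity on the points of $Z_\eta$.

Suppose that $s_h$ and $s_{h'}$ have the same image in $P_\eta$. Then $\alpha h'h^{-1}=i\alpha$ for some $i\in\mu_n(\eta)$. Since $\alpha_\eta$ is injective, $h'h^{-1}$ lies in $I_0$, and so $i^m=1$. Thus $i$ is trivial on $c_w(E_\eta)$, and $s_h=s_{h'}$ in $Q_\eta$.

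*Step 4. Conclusion.* Over a large open of $S_0$, both $Z$ and $R\times_{\pi_1,\mathscr X(n)}S_0$ are flat closed subschemes of $P$ with the same generic fiber, so they agree there. By Lemma 2.1, they are isomorphic over $P$. Since $R=\mathscr X(n)\times_{\mathscr X(H)}\mathscr X(n)$, the theorem follows from Step 2. ∎

**Corollary 5.5.** *The stack $\mathscr X_H$ is regular at every point whose underlying curve is an $n$-ordinary elliptic curve.*

*Proof.* In this case $Q=P$ in the preceding proof, so condition (iv) of Theorem 2.4 (b) holds. ∎

For $E\in\mathscr X(1)(S)$, call a function on $P_E$ *$H$-invariant* if the following holds over every strictly Henselian local $S$-scheme: it takes the same value at any two points of $P_E$ that are joined by an $H$-equivalence inducing the identity on $E$.

**Theorem 5.6.** *Let $S$ be any scheme and let $E\in\mathscr X(1)(S)$ be $n$-ordinary. Then $\mathscr X_H\times_{\mathscr X(1)}S$ is the relative spectrum of the algebra of $H$-invariant functions on $P_E$. In particular, the lifts of $E$ to $\mathscr X_H$ are the sections of this categorical quotient of $P_E$.*

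*Proof.* By Theorem 5.3, the $H$-invariant functions form the equalizer of the two maps $\mathscr B_S\rightrightarrows(\mathscr O_R)_S$. So we need the formation of this equalizer to commute with base change over the $n$-ordinary locus. Write $\varphi\colon\mathscr X(H)\to\mathscr X(1)$ for the structure map. It suffices to show that
$$\mathscr F\otimes\varphi_*\mathscr O_{\mathscr X(H)}\to\varphi_*\varphi^*\mathscr F$$
is an isomorphism on that locus for every quasi-coherent $\mathscr F$.

This is clear where $\varphi$ is finite. By Corollary 5.5 and Theorem 3.3, only cusps in positive characteristic remain. There we may make the flat base change to $W[[q]]$. By Theorem 4.3, the stack $\mathscr X(H)$ then becomes a disjoint union of stacks $[\operatorname{Spec}B/\mu_d]$, and $\varphi_*$ takes the weight zero part of a $\mathbb Z/d\mathbb Z$-graded module. This operation commutes with tensoring by $\mathscr F$. ∎

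## 6. Consequences for coarse moduli spaces

The local results above carry over to the coarse moduli space $X_H$ of $\mathscr X_H$. For $H=\Gamma_0(n)$, the following statement is contained in [Čes17, 6.7].

**Corollary 6.1.** *The scheme $X_H$ is regular at every noncuspidal $n$-ordinary point with $j\ne0,1728$. At a cusp of characteristic $p$, its completed strict local ring is the ring $B^{\mu_d}$ of Theorem 4.3 for the group $\pm H$. In particular, $X_H$ is regular at that cusp if and only if the index (4.1.1) for $\pm H$ equals $1$.*

*Proof.* We have $X_H=X(n)/\overline H$ by [DR73, IV.3.10], and $-1$ acts trivially on $X(n)$. So we may assume that $-1\in H$. Away from $j=0$ and $j=1728$, every object of $\mathscr X(1)$ has automorphism group scheme $\{\pm1\}$, and this group acts trivially on $\mathscr B^{\overline H}$. Over that locus, which contains the cusps, $\mathscr X_H\to X_H$ is therefore a $\{\pm1\}$-gerbe, and hence is étale. The claims now follow from Corollary 5.5 and Theorem 4.3. ∎
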